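\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{quoted}{Theorem}
\renewcommand{\thequoted}{\Alph{quoted}}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{illustration}{Illustration}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\begin{document}
\title[Global splitting of K\"ahler Poisson manifolds]{Foliations by Poisson Transversals\\and the Global Splitting\\of K\"ahler Poisson Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every holomorphic Poisson structure on a compact K\"ahler manifold admits a foliation by Poisson transversals complementary to its smallest symplectic leaves. In particular, the structure has a zero whenever the manifold has no holomorphic two-forms, so all the degeneracy loci in Bondal's conjecture are nonempty. On a projective manifold, we show that Weinstein's splitting theorem holds globally on the universal cover.

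These results come from a theorem on foliations: on a compact K\"ahler manifold, every regular foliation with vanishing first Chern class has a complementary foliation and torsion canonical bundle. In the projective case we obtain a Beauville--Bogomolov decomposition for such foliations.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

A submanifold $X$ of a Poisson manifold $(M,\pi)$ is a Poisson transversal if $TM|_X=TX\oplus\pi^{\sharp}(N^*X)$. Frejlich and M\u{a}rcu\c{t} showed that Poisson structures \cite{FM1}, Poisson maps and symplectic groupoids \cite{FM2} all have normal forms around such a submanifold. The prototype is Weinstein's splitting theorem \cite{Wei}: near a point of rank $2k$, the manifold is the product of a symplectic manifold of dimension $2k$ and a Poisson transversal whose Poisson structure vanishes at that point. These results take the transversal as given, and describe only a neighborhood of it.

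We show that, for holomorphic Poisson structures on compact K\"ahler manifolds, both the transversals and the splitting exist globally. Throughout, manifolds are complex and connected, Poisson structures are holomorphic, and a {\bf foliation} is an involutive holomorphic subbundle of the tangent bundle.

A foliation by Poisson transversals of codimension $2k$ can exist only if $\pi$ has rank at least $2k$ everywhere. Our first result is that the largest codimension allowed by this condition is always attained.

\begin{theorem}[Foliation by Poisson transversals]\label{T1}
Let $(M,\pi)$ be a compact K\"ahler Poisson manifold, and let $2k$ be the smallest dimension of a symplectic leaf.
\begin{enumerate}[a)]
\item There are foliations $F$ and $G$, with $F$ of rank $2k$, such that
\[TM=F\oplus G,\qquad \pi=\pi_F+\pi_G,\]
where $\pi_F\in H^0(\wedge^2F)$ is nondegenerate and $\pi_G\in H^0(\wedge^2G)$ has a zero. The leaves of $G$ are immersed Poisson transversals, and the decomposition is locally a product of Poisson manifolds.
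\item $k$ is the largest integer such that $\sigma^k(\pi^k)\neq0$ for some holomorphic two-form $\sigma$ on $M$.
\item Every nonempty closed analytic union of leaves contains a leaf of dimension $2k$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Existence of zeros]\label{C1}
A Poisson structure $\pi$ on a compact K\"ahler manifold has a zero if and only if $\sigma(\pi)=0$ for all holomorphic two-forms $\sigma$. In particular, every Poisson structure on a Fano or rationally connected manifold has a zero.
\end{corollary}

Bondal \cite{Bon} conjectured that, on a Fano manifold $M$, the locus where $\pi$ has rank at most $2j<\dim M$ has a component of dimension at least $2j+1$. This is known up to dimension four \cite{Pol,GP}; see \cite{Aza} for recent work. Corollary \ref{C1} shows that all these loci are nonempty, in every dimension. To our knowledge this was open even for projective spaces. We do not prove the bound on their dimension.

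Theorem \ref{T1} is deduced from a statement that does not involve Poisson structures. Chern classes are taken in real cohomology.

\begin{theorem}[Complementary foliations]\label{T2}
Let $F$ be a foliation with $c_1(F)=0$ on a compact K\"ahler manifold $M$. Then there is a foliation $G$ with $TM=F\oplus G$, and the line bundle $\det F$ is torsion.
\end{theorem}

On projective manifolds, these splittings of the tangent bundle integrate to products:

\begin{theorem}[Global splitting]\label{T3}
Let $M$ be a projective manifold, with universal cover $\widetilde M$.
\begin{enumerate}[a)]
\item Let $TM=F\oplus G$ be a pair of foliations with $c_1(F)=0$. Then
\[\widetilde M\cong (Y\times\C^m)\times X,\]
with $F$ and $G$ tangent to the two factors, where $Y$ is compact, simply connected and has trivial canonical bundle. A finite \'etale cover of $M$ is a product $Y\times M'$ on which $F=TY\oplus F'$, with $F'$ a unitary flat bundle.
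\item For every Poisson structure $\pi$ on $M$ there is a Poisson isomorphism
\[(\widetilde M,\pi)\cong (Y,\omega_Y)\times(\C^{2l},\omega_{\mathrm{can}})\times(X,\pi_X),\]
where $Y$ is a compact, simply connected symplectic manifold, and $\pi_X$ has a zero.
\end{enumerate}
\end{theorem}

Let us place these results among earlier ones. The question answered by Theorem \ref{T2} goes back to Sommese's work on vector fields \cite{Som}. Touzet \cite{Tou} treated codimension one. Loray, Pereira and Touzet \cite{LPT} obtained the complement when $K_M$ is pseudoeffective, using a theorem of Demailly \cite{Dem}, and also when $M$ is projective and $F$ has a compact leaf. The global splitting problem for Poisson structures was taken up by Druel, Pereira, Pym and Touzet. In \cite{DPPT1} they split off a compact leaf with finite fundamental group, by means of subcalibrations, a notion they attribute to Frejlich and M\u{a}rcu\c{t}. In \cite{DPPT2} they treat numerically flat foliations, and foliations and Poisson structures of rank two on projective manifolds, and they obtain cases of Corollary \ref{C1}. Our results need no hypothesis on the rank, on the leaves, or on $K_M$.

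The new ingredient is Proposition \ref{P}, which handles uniruled manifolds. Hodge theory reduces Theorem \ref{T2} to a minimal invariant subvariety. There we take a rational curve of least area among those with positive first Chern number, and slide it along the leaves. Bott's vanishing theorem prevents it from sliding with one point held fixed, so it sweeps out a plaque. Minimality then turns these curves into a smooth fibration along which the foliation descends, and we use induction. The passage from Theorem \ref{T2} to Theorem \ref{T1} follows the method of \cite{DPPT1}, and the passage to Theorem \ref{T3} follows the strategy of \cite{PT,Dr2,HP}. For non-projective $M$, Theorems \ref{T1} and \ref{T2} use Ou's characterization of uniruled K\"ahler manifolds \cite{Ou}.

The last section gives applications, and examples showing that the hypotheses are needed.

\section{Preliminaries on polyvector fields and foliations}

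Let $(M,\kappa)$ be a compact K\"ahler manifold of dimension $n$. A line bundle $L$ with $c_1(L)=0$ has a flat unitary connection. Holomorphic $L$-valued $p$-forms are closed for this connection, and their conjugates are exactly the harmonic $(0,p)$-forms with values in $L^{-1}$.

The map $v\mapsto\iota_v\kappa$ extends multiplicatively to a map $\xi\mapsto\xi^{\flat}$ from $p$-vectors to $(0,p)$-forms. If $\xi\in H^0(\wedge^pTM\otimes L^{-1})$, then $\xi^\flat$ is $\bar\partial$-closed, so it has a class
\[[\xi^\flat]\in H^p(M,L^{-1}).\]
The next two lemmas are standard; compare \cite{LPT,DPPT1}.

\begin{lemma}\label{L1}
The class $[\xi^\flat]$ is nonzero if and only if $\beta(\xi)=1$ for some $\beta\in H^0(\Omega^p_M\otimes L)$. If $Z\subset M$ is a compact submanifold along which $\xi$ lies in $\wedge^pTZ\otimes L^{-1}$, then $[\xi^\flat]$ restricts to $[(\xi|_Z)^\flat]$.
\end{lemma}
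\begin{proof}
Up to a nonzero universal factor, the pointwise Hermitian product of $\xi^\flat$ with $\bar\beta$ is $\beta(\xi)$. This function is holomorphic, hence constant. So the harmonic part of $\xi^\flat$ vanishes exactly when all these constants do. The second assertion already holds for the forms.
\end{proof}

A saturated subsheaf $E\subset TM$ of rank $p$ defines a section $\xi_E$ of $\wedge^pTM\otimes(\det E)^{-1}$.

\begin{lemma}\label{L2}
Suppose that $c_1(E)=0$. Then $[\xi_E^\flat]\neq0$ if and only if $E$ is a subbundle with a holomorphic complement in $TM$. Every such complement is involutive.
\end{lemma}
\begin{proof}
If $\beta(\xi_E)=1$, then $\xi_E$ has no zeros, so $E$ is a subbundle. The map
\[TM\to\wedge^{p-1}E^*\otimes\det E\cong E,\qquad v\mapsto(\iota_v\beta)|_E,\]
is an isomorphism on $E$, so its kernel is a complement. Conversely, a projection $P:TM\to E$ gives the form $\beta=\wedge^pP\in H^0(\Omega^p_M\otimes\det E)$, with $\beta(\xi_E)=1$. As $\beta$ is closed, its kernel $\ker P$ is involutive.
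\end{proof}

We call a subset {\bf invariant} if it is a union of leaves. A {\bf minimal set} is one that is minimal among the nonempty, invariant, closed analytic subsets.

\begin{lemma}\label{L3}
\begin{enumerate}[a)]
\item Consider a foliation or a Poisson structure on $M$, and a nonempty, invariant, closed analytic set whose leaves all have the same dimension. This set contains a minimal set, which is a connected submanifold.
\item A closed analytic set that contains a plaque of a foliation contains a minimal set.
\end{enumerate}
\end{lemma}
\begin{proof}
a) Descending chains of compact analytic sets terminate, so minimal sets exist. In a foliation chart, or in a Weinstein chart, an invariant subset of the given set is the product of a plaque with a subset of the transversal. Hence the singular locus of a minimal set is invariant, and therefore empty.

b) Take a foliation chart with coordinates $w$ along the plaques and $y$ transverse to them, in which the set is given by equations $g_i(w,y)=0$. The points whose plaque lies in the set are given by $g_i(\cdot,y)\equiv0$. They form a nonempty, invariant, closed analytic set.
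\end{proof}

We use Bott's vanishing theorem in the following form.

\begin{lemma}\label{L4}
Let $F$ be a foliation with $c_1(F)=0$, and let $A\subset M$ be an irreducible closed analytic set of dimension $d$. If $T_zA\cap F_z\neq0$ for a dense set of smooth points $z\in A$, then $\int_Ac_1(M)^d=0$.
\end{lemma}
\begin{proof}
We have $c_1(M)=c_1(TM/F)$. In foliation charts, the transition functions of $\det(TM/F)$ depend only on the transverse coordinates $y$. A partition of unity therefore gives a connection whose local connection forms, and hence whose curvature, lie in the ideal generated by the $dy_i$. As $y|_A$ has rank less than $d$, the $d$-th power of this ideal vanishes on the smooth locus of $A$.
\end{proof}

We shall also need the following results.

\begin{quoted}[{\cite[Theorem 5.2]{LPT}, based on \cite{Dem}}]\label{QA}
If $K_M$ is pseudoeffective, then every foliation $F$ on $M$ with $c_1(F)=0$ has a holomorphic complement.
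\end{quoted}

\begin{quoted}[\cite{Mor} for projective $M$, \cite{Ou} in general]\label{QB}
If $K_M$ is not pseudoeffective, then $M$ contains a rational curve $C$ with $\int_Cc_1(M)>0$.
\end{quoted}

\begin{quoted}[\cite{Cam}]\label{QC}
Consider an irreducible compact family of rational curves covering $M$. There is a meromorphic map on $M$ which restricts, on a dense Zariski open set, to a proper submersion with connected fibers, and whose very general fiber is an equivalence class for the relation of being joined by a chain of curves of the family. Such a fiber is projective and rationally connected.
\end{quoted}

\begin{quoted}[{\cite{Per}, \cite[Corollary 2.11]{Hor}}]\label{QD}
If a foliation on $M$ has a compact leaf with finite holonomy, then all its leaves are compact with finite holonomy. If it has a compact rationally connected leaf, then its leaves are the fibers of a submersion onto a compact manifold.
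\end{quoted}

\section{Foliations by Poisson transversals}

Here we derive Theorem \ref{T1} from Theorem \ref{T2}, which is proved independently in the next section.

\begin{proof}[Proof of Theorem \ref{T1}]
\emph{Step 1: A holomorphic two-form.} Let $A$ be a nonempty, invariant, closed analytic set, and let $2j$ be the smallest rank of $\pi$ on $A$. If $j=0$, then $k=0$. Suppose $j\geq1$. By Lemma \ref{L3}, the locus in $A$ where the rank is $2j$ contains a compact invariant submanifold $Z$. The symplectic leaves form a foliation on $Z$, whose determinant is trivialized by $\pi^j$. By Theorem \ref{T2} and Lemma \ref{L2}, the class $[(\pi^j)^\flat]=[\pi^\flat]^j$ is nonzero on $Z$. By Lemma \ref{L1}, it is nonzero on $M$.

Let $\sigma$ be the holomorphic two-form on $M$ with $[\pi^\flat]=[\bar\sigma]$. Then $\bar\sigma^j\neq0$ is the harmonic part of $(\pi^j)^\flat$, so these two forms have nonzero inner product. As in Lemma \ref{L1}, this says that $\sigma^j(\pi^j)$ is a nonzero constant. Thus $\pi$ has rank at least $2j$ everywhere, and $j=k$. This proves c). Taking $A=M$ proves b), since for $i>k$ the constant $\sigma^i(\pi^i)$ vanishes at the points of rank $2k$.

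\smallskip
\noindent\emph{Step 2: Splitting the tangent bundle.} We may assume $k\geq1$. Regard $\sigma$ as a map $TM\to T^*M$, and let $\Theta=\pi^\sharp\circ\sigma$. The characteristic polynomial of $\Theta$ is constant, because $M$ is compact. At a point of rank $2k$, the condition $\sigma^k(\pi^k)\neq0$ says that $\sigma$ is nondegenerate on the image of $\pi^\sharp$. So $\Theta$ has exactly $2k$ nonzero eigenvalues, counted with multiplicity, and
\[TM=F\oplus G,\qquad F:=\operatorname{im}\Theta^n,\quad G:=\ker\Theta^n,\]
is a holomorphic splitting with $F$ of rank $2k$. The projection $P$ onto $F$ is a polynomial in $\Theta$. From $\Theta\pi^\sharp=\pi^\sharp\Theta^*$ we get $P\pi^\sharp=\pi^\sharp P^*$, so $\pi=\pi_F+\pi_G$ has no mixed term. Since $F\subset\operatorname{im}\pi^\sharp$, the bivector $\pi_F$ is nondegenerate on $F$, and $\pi_G$ vanishes where $\pi$ has rank $2k$.

\smallskip
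\noindent\emph{Step 3: The local product.} Let $\omega$ be the inverse of $\pi_F$, extended by zero on $G$. It is holomorphic, hence closed. So $G=\ker\omega$ is a foliation, and locally $\omega$ is the pullback of a symplectic form under a submersion $\varphi$ with $\ker d\varphi=G$. As $d\varphi(\pi)=d\varphi(\pi_F)$, the map $\varphi$ is Poisson, and its fibers are Poisson transversals (compare \cite[Lemma 1]{FM2}). Pull back Darboux coordinates by $\varphi$. Their Hamiltonian vector fields commute, form a frame of $F$, and preserve $\pi$ and $G$. Thus $F$ is a foliation, and the flows of these vector fields give the local product decomposition.
\end{proof}

Corollary \ref{C1} follows from b), since rationally connected manifolds, and in particular Fano manifolds, have no nonzero holomorphic two-forms.

\section{Rational curves and complementary foliations}

The following proposition is the central step of the paper. Deformations of curves along a foliation appear in \cite{BM,LPT}, and Bott's theorem is applied to foliations on weak Fano manifolds in \cite{Dr1}.

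\begin{proposition}\label{P}
Let $F$ be a foliation of rank $p$ with $c_1(F)=0$ on a compact K\"ahler manifold $(Z,\kappa)$. Assume that $Z$ is a minimal set, and that it contains a rational curve on which $c_1(Z)$ is positive. Then there are a submersion $f:Z\to S$ onto a compact K\"ahler manifold of smaller dimension, and a foliation $F_S$ on $S$ with $c_1(F_S)=0$, such that $df$ maps $F$ isomorphically onto $f^*F_S$.
\end{proposition}

\begin{proof}
\emph{Step 1: A compact family of rational curves.} By Gromov compactness, among the holomorphic maps $\PP^1\to Z$ on which $c_1(Z)$ is positive there is one of least area. Let $\mathcal H$ be the reduced space of all holomorphic maps $\PP^1\to Z$ in its homology class. This class is represented neither by a multiple cover nor by a union of several rational curves: otherwise some component would have positive Chern number and smaller area. Hence $\mathrm{PGL}_2$ acts freely and properly on $\mathcal H$, and the quotient $V$ is compact. We obtain a $\PP^1$-bundle and an evaluation map
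\[U:=\mathcal H\times_{\mathrm{PGL}_2}\PP^1\to V,\qquad e:U\to Z.\]
The space $V$ injects into the cycle space of $Z$. So $V$, $U$, their products and the closed subspaces of these belong to Fujiki's class $\mathcal C$ \cite{Fuj}: each irreducible component is the image of a compact K\"ahler manifold. (If $Z$ is projective, this is an unsplit family of rational curves in the usual sense.)

For $x\in Z$, let $Z_m(x)$ be the set of points joined to $x$ by a chain of at most $m$ curves from $V$. By Remmert's proper mapping theorem, $Z_m(x)$ is a closed analytic set, and so is
\[\mathcal R_m:=\{(x,z): z\in Z_m(x)\}\subset Z\times Z.\]

\smallskip
\noindent\emph{Step 2: Positivity of $c_1(Z)$ on $Z_m(x)$.} Choose $a>0$ such that $\gamma:=c_1(Z)-a[\kappa]$ vanishes on the curves of $V$. Define maps $g_j:T_j\to Z$ by starting with the inclusion of $T_0=\{x\}$ and setting
\[T_j':=T_j\times_ZU,\qquad T_{j+1}:=T'_j\times_VU,\]
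with $g_{j+1}$ given by $e$ on the last factor. Then $Z_m(x)=\bigcup_{j\leq m}g_j(T_j)$. The $\PP^1$-bundle $T_{j+1}\to T'_j$ has a diagonal section, along which $g_{j+1}$ agrees with $g_j$. If $g_j^*\gamma=0$, then $g_{j+1}^*\gamma$ vanishes on this section and on the fibers, so it is zero by the Leray--Hirsch theorem. Therefore $g_j^*\gamma=0$ in $H^2(T_j,\R)$ for all $j$.

Let $A\subset Z_m(x)$ be an irreducible closed analytic set of dimension $d$. There are a compact K\"ahler manifold $(A',\kappa')$ and a surjection $g:A'\to A$ that factors through some $T_j$. Integration along the fibers gives a constant $b>0$ such that
\[\int_{A'}g^*\eta\wedge(\kappa')^{\dim A'-d}=b\int_A\eta\]
for every closed $2d$-form $\eta$ on $Z$. Since $g^*\gamma=0$, we conclude that
\begin{equation}\label{pos}
\int_Ac_1(Z)^d=a^d\int_A\kappa^d>0.
\end{equation}

\smallskip
\noindent\emph{Step 3: $Z_m(x)$ meets each plaque of $F$ in a discrete set.} Let $B\subset Z_m(x)$ consist of the points that are not isolated in the intersection of $Z_m(x)$ with their plaque. By analytic semicontinuity of fiber dimension, applied to the transverse coordinates, $B$ is a closed analytic set. Suppose that it has an irreducible component $A$. Let $z$ be a smooth point of $A$ lying on no other component. The intersection of $Z_m(x)$ with the plaque of $z$ contains a curve germ through $z$. This germ lies in $B$, hence in $A$, so $T_zA\cap F_z\neq0$. Now Lemma \ref{L4} contradicts \eqref{pos}. So $B$ is empty.

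In particular, the transverse coordinates have discrete fibers on any submanifold of $Z$, closed or not, that is contained in $Z_m(x)$. They are therefore generically immersive on it:
\begin{equation}\label{gen}
Q\subset Z_m(x)\text{ a submanifold}\ \Longrightarrow\ T_zQ\cap F_z=0\text{ for general }z\in Q.
\end{equation}

\smallskip
\noindent\emph{Step 4: The curves cover $Z$.} Fix $u\in\mathcal H$, with graph $\Gamma\subset\PP^1\times Z$, and put $x=u(0)$. In terms of transverse coordinates $y$, the equations $y(z)=y(u(t))$ define a germ of a submanifold $W\subset\PP^1\times Z$ along $\Gamma$, which does not depend on the charts. Its fiber $W_t$ over $t\in\PP^1$ is a small plaque through $u(t)$. The normal bundle of $\Gamma$ in $W$ is $u^*F$, which has degree zero. Hence the germ $D$ of the space of deformations of $\Gamma$ inside $W$ satisfies
\[\dim D\geq h^0(u^*F)-h^1(u^*F)=p.\]
The points of $D$ are graphs of maps $u'\in\mathcal H$ with $u'(t)\in W_t$ for all $t$. Consider
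\[\mathrm{ev}:D\to W_0,\qquad u'\mapsto u'(0).\]
If $u'(0)=x$, then $u'(t)$ lies in $Z_1(x)\cap W_t$, which is discrete by Step 3. So $u'(t)=u(t)$ on the connected component of $u$ in $\mathrm{ev}^{-1}(x)$; that is, $u$ is isolated in its fiber. Thus $\mathrm{ev}$ is a finite map germ. Since $\dim D\geq p=\dim W_0$, its image contains a neighborhood of $x$ in $W_0$.

So the closed analytic set $e(U)$ contains a plaque. By Lemma \ref{L3} and minimality, $e(U)=Z$. Replace $V$ by an irreducible component whose curves cover $Z$. This can only shrink the sets $Z_m(x)$, so \eqref{gen} remains true.

\smallskip
\noindent\emph{Step 5: The foliation descends generically.} Let $f:Z^0\to S^0$ be the proper submersion given by Theorem \ref{QC}, and let $r\geq1$ be the dimension of its fibers. Over very general points of $S^0$, the connected manifold $Z^0\times_{S^0}Z^0$ is covered by the analytic sets $\mathcal R_m$. By Baire's theorem it is contained in one of them. Fix such an $m$, so that the fiber through any $x\in Z^0$ lies in $Z_m(x)$.

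By \eqref{gen}, on each fiber $\Phi=f^{-1}(s)$ the map $df:F|_\Phi\to T_sS^0\otimes\cO_\Phi$ is generically injective. Its top exterior power is a nonzero holomorphic section of the unitary flat bundle $\det F^*|_\Phi\otimes\wedge^pT_sS^0$, and so it is parallel. Hence $df$ is injective on $F$ along all of $\Phi$, with constant image. These images form a subbundle $F_S\subset TS^0$. It is involutive, because the images of plaques of $F$ are integral manifolds. So $F\oplus\ker df=df^{-1}(F_S)$ is a foliation on $Z^0$.

\smallskip
\noindent\emph{Step 6: The fibration extends to $Z$.} Let $R\subset TZ$ be the saturated subsheaf extending $\ker df$. Put $N=TZ/F$, and let $N_1\subset N$ be the saturation of the image of $R$. By Step 5, the Bott connection of $F$ preserves $N_1$ over $Z^0$. It then does so everywhere, since $N/N_1$ is torsion free. So the locus where $N/N_1$ is not locally free is invariant, and by minimality it is empty. Thus $N_1$ is a subbundle of rank $r$.

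The map $\jmath:R\to N_1$ is an isomorphism over $Z^0$. Suppose that its determinant vanishes along a prime divisor $\Delta$. Near a general point $z\in\Delta$, the sheaf $R$ is a foliation and $Z\setminus Z^0$ coincides with $\Delta$. Let $Q$ be a small plaque of $R$ through $z$. Since $Z^0$ is a union of compact leaves of $R$, we have $Q\subset\Delta$. The plaque of $R$ through a nearby point $z'\in Z^0$ lies in $Z_m(z')$. Letting $z'$ tend to $z$, and using that $\mathcal R_m$ is closed, we get $Q\subset Z_m(z)$. By \eqref{gen}, $\jmath$ is injective at a general point of $Q$. This contradicts $Q\subset\Delta$.

So $\jmath$ is an isomorphism in codimension one. As $R$ is reflexive, it is an isomorphism everywhere. Therefore $R$ is a subbundle of $TZ$ with $R\cap F=0$ at every point. By Theorem \ref{QD}, its leaves are the fibers of a submersion $f:Z\to S$, and the fiber integral of $\kappa^{r+1}$ is a K\"ahler form on $S$. The argument of Step 5 now applies to every fiber, and gives a foliation $F_S$ with $F\cong f^*F_S$. Finally, $c_1(F_S)=0$, because $Z$ is K\"ahler and so $f^*$ is injective in real cohomology.
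\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $p$ be the rank of $F$, which we may assume positive.

\smallskip
\noindent\emph{Step 1: The complement.} We use induction on $\dim M$. Let $Z\subset M$ be a minimal set; it is a submanifold by Lemma \ref{L3}. We claim that $F|_Z$ has a holomorphic complement in $TZ$. If $K_Z$ is pseudoeffective, this is Theorem \ref{QA}. Otherwise Theorem \ref{QB} and Proposition \ref{P} give $f:Z\to S$ with $\dim S<\dim M$. (If $M$ is projective, then $S$ is K\"ahler and Moishezon, hence projective.) By induction $F_S$ has a complement $G_S$, and then $df^{-1}(G_S)$ is a complement of $F|_Z$.

By Lemmas \ref{L1} and \ref{L2}, the class $[\xi_F^\flat]$ has nonzero restriction to $Z$, so it is nonzero on $M$. Lemma \ref{L2} now gives a complementary foliation on $M$.

\smallskip
\noindent\emph{Step 2: Torsion.} As in \cite{LPT}, we use cohomology jump loci. Choose $\beta\in H^0(\Omega_M^p\otimes\det F)$ with $\beta(\xi_F)=1$. By \cite{Wang}, the set
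\[\{L\in\operatorname{Pic}(M): c_1(L)=0,\ h^0(\Omega_M^p\otimes L)\geq h^0(\Omega_M^p\otimes\det F)\}\]
is a finite union of torsion translates of subtori. Let $\Sigma$ be one of these translates containing $\det F$. By semicontinuity, $h^0(\Omega^p_M\otimes L)$ is constant for $L\in\Sigma$ near $\det F$, so $\beta$ deforms along $\Sigma$. Hence $a\cup\beta=0$ in $H^1(\Omega_M^p\otimes\det F)$ for every $a\in H^1(\cO_M)$ tangent to $\Sigma$. Contraction with $\xi_F$ gives $a=0$. So $\Sigma$ is a point, and $\det F$ is torsion.
\end{proof}

\section{The global splitting theorem}

In this section $M$ is projective of dimension $n$, and $\kappa$ represents an ample class $H$. We use two criteria for the algebraicity of leaves.

\begin{quoted}[{\cite[Theorem 1.1]{CP}}]\label{QE}
An involutive saturated subsheaf of $TM$ whose minimal slope with respect to some movable curve class is positive has algebraic leaves, and the closure of its general leaf is rationally connected.
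\end{quoted}

\begin{quoted}[{\cite[Theorem 1.1]{HP} with \cite[Proposition 8.4]{Dr2}}]\label{QF}
Let $E$ be a foliation on $M$ with $c_1(E)=0$ and $c_2(E)\cdot H^{n-2}\neq0$. If all symmetric powers of $E$ are $H$-stable, then $E$ has algebraic leaves.
\end{quoted}

\subsection*{The summands of the foliation}

Fix foliations with $TM=F\oplus G$ and $c_1(F)=0$, and let $p$ be the rank of $F$.

\begin{lemma}\label{L5}
The bundle $F$ is $H$-polystable. In any holomorphic decomposition $F=\bigoplus F_i$, we have $c_1(F_i)=0$, and both $F_i$ and $G_i:=G\oplus\bigoplus_{j\neq i}F_j$ are foliations.
\end{lemma}
\begin{proof}
Let $E\subset F$ be a nonzero saturated subsheaf. We first show that $\det E^*$ is pseudoeffective. If not, then $E$ has positive slope for some movable class \cite{BDPP}. Let $E'$ be the maximal destabilizing subsheaf of $F$ for this class. The map $\wedge^2E'\to F/E'$ induced by the bracket vanishes, by comparison of slopes. So Theorem \ref{QE} applies to $E'$, and $M$ is covered by rational curves tangent to $F$. Such a curve through a very general point is free, so $c_1(M)$ is positive on it. This contradicts Lemma \ref{L4}.

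Thus $F$ is semistable, and if $E$ has degree zero then $c_1(E)=0$. We show that in this case $E$ is a direct summand. Let $\beta$ be the top exterior power of the projection $TM\to F$ along $G$, and put $\beta_E=\iota_{\xi_E}\beta$. Both are holomorphic forms with unitary flat coefficients, so they are closed. Hence
\[I:=\int_M\xi_E^\flat\wedge\overline{\beta_E}\wedge\beta\wedge\kappa^{n-p}\]
depends on $\xi_E^\flat$ only through its class. At a point, choose a unitary frame $e_1,\dots,e_n$ whose last $n-p$ vectors span $G$, and write $\xi_E=\sum_J\xi^Je_J$. Up to a nonzero universal constant, the integrand is
\[|\beta|^2\sum_{J\subset\{1,\dots,p\}}|\xi^J|^2\,\kappa^n.\]
This is generically positive, because $E\cap G=0$. So $I\neq0$ and $[\xi_E^\flat]\neq0$. By Lemma \ref{L2}, $E$ is a direct summand of $TM$, hence of $F$. So $F$ is polystable.

Each summand $F_i$ has degree zero, so $c_1(F_i)=0$. By Lemma \ref{L2}, its complement $G_i$ is involutive. Then so is $F_i=F\cap\bigcap_{j\neq i}G_j$.
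\end{proof}

\begin{lemma}\label{L6}
On a finite \'etale cover of $M$ there is a decomposition $F=\bigoplus F_i$ in which each $F_i$ either is a unitary flat bundle, or has compact leaves with finite holonomy.
\end{lemma}
\begin{proof}
By Lemma \ref{L5} and \cite{UY}, $F$ has a Hermite--Einstein metric. Pass to a finite \'etale cover on which the closure of the holonomy group of its Chern connection is connected. Decompose $F$ there into irreducible parallel subbundles. Let $E=F_i$ be one of them, with fiber $E_0$, and let $K\subset U(E_0)$ be the closure of its holonomy group. By Lemma \ref{L5} and Theorem \ref{T2}, $\det E$ is torsion. As $K$ is connected, $K\subset SU(E_0)$. By irreducibility, the complexified Lie algebra $\mathfrak k\subset\mathfrak{sl}(E_0)$ is semisimple or zero.

Assume that $E$ is not flat. By the Kobayashi--L\"ubke inequality, $c_2(E)\cdot H^{n-2}>0$. Consider the skew-symmetrization
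\[\delta:E_0^*\otimes\mathfrak k\to\wedge^2E_0^*\otimes E_0.\]
Suppose that $\delta$ is injective, and choose a $K$-invariant complement to its image. The bundle $E$ has a holomorphic reduction to the complexification $K_\C$. Locally, there is exactly one holomorphic partial $K_\C$-connection on $E$, along the foliation $E$, whose torsion lies in the chosen complement. By uniqueness it is globally defined. Along $G_i$, the bundle $E\cong TM/G_i$ carries the Bott connection. Together these give a holomorphic connection on $E$. By Atiyah's theorem $c_2(E)=0$, a contradiction.

So the first prolongation $\ker\delta$ is nonzero. By the classification of Cartan and Kobayashi--Nagano \cite{KN}, the only irreducible semisimple complex linear Lie algebras with this property are $\mathfrak{sl}(E_0)$ and $\mathfrak{sp}(E_0)$. In both cases all symmetric powers of $E_0$ are irreducible. The symmetric powers of $E$ are then irreducible Hermite--Einstein bundles, hence stable. By Theorem \ref{QF}, $E$ has algebraic leaves. Since $E$ has no singularities, its general leaf is compact with trivial holonomy, and Theorem \ref{QD} applies.
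\end{proof}

\subsection*{The product decomposition}

\begin{proof}[Proof of Theorem \ref{T3}]
Replace $M$ by the cover given by Lemma \ref{L6}.

\smallskip
\noindent\emph{Step 1: Invariant metrics.} We construct on each $F_i$ a Hermitian metric that is invariant under the holonomy of $G_i$, and is Ricci-flat K\"ahler on the leaves of $F_i$.

If $F_i$ is unitary flat, the projection $TM\to F_i$ is a closed $F_i$-valued one-form. In a local parallel unitary frame it reads $(dw_1,\dots,dw_r)$, where the $w_a$ are constant along $G_i$. We take the metric $\sum|dw_a|^2$.

If $F_i$ has compact leaves, then each leaf $\Lambda$ has $c_1(\Lambda)=0$. We give it Yau's Ricci-flat metric in the class of $\kappa|_\Lambda$. By Reeb stability, a neighborhood of $\Lambda$ has a finite cover on which $F_i$ is given by a proper submersion onto a ball. There $G_i$ is a flat holomorphic Ehresmann connection, and it identifies the cover with the product of a fiber and the ball. The class of $\kappa$ on the fibers is constant in this trivialization. By uniqueness of Ricci-flat metrics, so is the metric.

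\smallskip
\noindent\emph{Step 2: The universal cover.} Since $F$ and all the $G_i$ are involutive, $M$ is locally a product of plaques of the $F_i$ and of $G$. In such a chart, the metric on $F_i$ depends only on the corresponding factor. Take the orthogonal sum of these metrics and of any metric on $G$. Then $F$ is totally geodesic, and its orthogonal complement $G$ is involutive. By the theorem of Blumenthal and Hebda \cite{BH}, such a pair of foliations on a complete Riemannian manifold comes from a product decomposition of the universal cover:
\[\widetilde M\cong\widetilde\Lambda\times X.\]
Here $\widetilde\Lambda$ and $X$ are the universal covers of a leaf of $F$ and of a leaf of $G$. The decomposition is holomorphic, because both foliations are.

By de Rham's theorem, $\widetilde\Lambda$ is a product of Euclidean spaces and of universal covers of compact Ricci-flat K\"ahler manifolds. By the Beauville--Bogomolov theorem \cite{Bea}, $\widetilde\Lambda=Y\times\C^m$ with $Y$ as in a). Deck transformations preserve $F$, $G$ and the metric on $F$, so they act factor by factor on $Y\times\C^m\times X$. On $Y$ they act through its group of holomorphic isometries, which is finite. The kernel of this action defines the finite cover $Y\times M'$. This proves a).

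\smallskip
\noindent\emph{Step 3: Poisson structures.} Apply a) to the foliations of Theorem \ref{T1}; here $c_1(F)=0$ because $\pi_F$ is nondegenerate. Since $\pi_F+\pi_G$ is locally a product, $\pi_F$ comes from a symplectic form $\omega$ on $Y\times\C^m$, and $\pi_G$ comes from a Poisson structure $\pi_X$ on $X$, which has a zero. As $Y$ has no holomorphic one-forms, we can write
\[\omega=\sum_a g_a(w)\,\sigma_a+\sum_{i<j}g_{ij}(w)\,dw_i\wedge dw_j,\]
where the $\sigma_a$ form a basis of $H^0(\Omega_Y^2)$ and the coefficients are entire functions on $\C^m$. The form $\omega$ is bounded, because it comes from the compact manifold $M$. So the coefficients are constant, which proves b).
\end{proof}

\section{Illustrations}

We begin with two classes of Poisson manifolds for which Theorem \ref{T3} takes a simpler form.

\begin{illustration}
\begin{enumerate}[a)]
\item Every simply connected projective Poisson manifold is the product of a symplectic manifold and a Poisson manifold with a zero.
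\item A projective Poisson manifold of constant rank has universal cover
\[(Y,\omega_Y)\times(\C^{2l},\omega_{\mathrm{can}})\times(X,0).\]
\end{enumerate}
\end{illustration}
\begin{proof}
In a), compactness of $\widetilde M$ forces $l=0$. In b), $\pi_X$ has constant rank and has a zero.
\end{proof}

Unlike $Y$, the factor $\C^{2l}$ need not split off on a finite cover: take a constant bivector of rank two on a simple abelian threefold.

The next statement is the Poisson counterpart of the existence of point modules for a noncommutative graded algebra.

\begin{illustration}
Let $\pi$ be a Poisson structure on $\C^{n+1}$ with homogeneous quadratic coefficients. Every Poisson subvariety that is a cone of positive dimension contains a point $a\neq0$ at which $\pi_a=a\wedge b$ for some $b\in\C^{n+1}$.
\end{illustration}
\begin{proof}
The structure descends to $\PP^n$, and the cone gives a nonempty Poisson subvariety. By Theorem \ref{T1} b) and c), this subvariety contains a zero $[a]$. This means that $\pi_a$ maps to zero in $\wedge^2(\C^{n+1}/\C a)$.
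\end{proof}

\begin{illustration}
Neither the Jacobi identity nor the K\"ahler hypothesis can be omitted.
\begin{enumerate}[a)]
\item There are holomorphic bivector fields without zeros on $\PP^4$.
\item Theorems \ref{T1} a) and \ref{T2} fail on some compact complex manifolds.
\end{enumerate}
\end{illustration}
\begin{proof}
a) The bundle $\wedge^2T\PP^4$ is globally generated and has rank $6>4$, so its general section has no zeros.

b) Let $M$ be the product of two Iwasawa manifolds. Its tangent bundle has a holomorphic frame $x_i,y_i,z_i$, for $i=1,2$, whose only nonzero brackets are $[x_i,y_i]=z_i$. Then $\pi=z_1\wedge z_2$ is a Poisson structure of constant rank two. Holomorphic functions on $M$ are constant, so any holomorphic complement to the span of $z_1,z_2$ contains sections $x_1+v$ and $y_1+v'$, where $v$ and $v'$ are constant combinations of $z_1,z_2$. Their bracket is $z_1$, so the complement is not involutive.
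\end{proof}

\begin{thebibliography}{99}
\bibitem{Aza} D.~Aza, \emph{A note on Bondal's conjecture}, arXiv:2604.07217.
\bibitem{Bea} A.~Beauville, \emph{Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. 18 (1983).
\bibitem{BH} R.~Blumenthal, J.~Hebda, \emph{De Rham decomposition theorems for foliated manifolds}, Ann. Inst. Fourier 33 (1983).
\bibitem{BM} F.~Bogomolov, M.~McQuillan, \emph{Rational curves on foliated varieties}, in: Foliation Theory in Algebraic Geometry, Springer, 2016.
\bibitem{Bon} A.~Bondal, \emph{Non-commutative deformations and Poisson brackets on projective spaces}, Max-Planck-Institut preprint, 1993.
\bibitem{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un, T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).
\bibitem{Cam} F.~Campana, \emph{Orbifolds, special varieties and classification theory: an appendix}, Ann. Inst. Fourier 54 (2004); and \emph{Cor\'eduction alg\'ebrique d'un espace analytique faiblement k\"ahl\'erien compact}, Invent. Math. 63 (1981).
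\bibitem{CP} F.~Campana, M.~P\u{a}un, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019).
\bibitem{Dem} J.-P.~Demailly, \emph{On the Frobenius integrability of certain holomorphic $p$-forms}, in: Complex Geometry, Springer, 2002.
\bibitem{Dr1} S.~Druel, \emph{Regular foliations on weak Fano manifolds}, Ann. Fac. Sci. Toulouse Math. 26 (2017).
\bibitem{Dr2} S.~Druel, \emph{A decomposition theorem for singular spaces with trivial canonical class of dimension at most five}, Invent. Math. 211 (2018).
\bibitem{DPPT1} S.~Druel, J.~V.~Pereira, B.~Pym, F.~Touzet, \emph{A global Weinstein splitting theorem for holomorphic Poisson manifolds}, Geom. Topol. 26 (2022).
\bibitem{DPPT2} S.~Druel, J.~V.~Pereira, B.~Pym, F.~Touzet, \emph{Numerically flat foliations on K\"ahler manifolds}, preprint, 2024.
\bibitem{FM1} P.~Frejlich, I.~M\u{a}rcu\c{t}, \emph{The normal form theorem around Poisson transversals}, Pacific J. Math. 287 (2017).
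\bibitem{FM2} P.~Frejlich, I.~M\u{a}rcu\c{t}, \emph{Normal forms for Poisson maps and symplectic groupoids around Poisson transversals}, Lett. Math. Phys. 108 (2018).
\bibitem{Fuj} A.~Fujiki, \emph{Closedness of the Douady spaces of compact K\"ahler spaces}, Publ. RIMS 14 (1978); and \emph{On the Douady space of a compact complex space in the category $\mathcal C$}, Nagoya Math. J. 85 (1982).
\bibitem{GP} M.~Gualtieri, B.~Pym, \emph{Poisson modules and degeneracy loci}, Proc. London Math. Soc. 107 (2013).
\bibitem{Hor} A.~H\"oring, \emph{Uniruled varieties with split tangent bundle}, Math. Z. 256 (2007).
\bibitem{HP} A.~H\"oring, T.~Peternell, \emph{Algebraic integrability of foliations with numerically trivial canonical bundle}, Invent. Math. 216 (2019).
\bibitem{KN} S.~Kobayashi, T.~Nagano, \emph{On filtered Lie algebras and geometric structures I--III}, J. Math. Mech. 13 (1964), 14 (1965).
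\bibitem{LPT} F.~Loray, J.~V.~Pereira, F.~Touzet, \emph{Singular foliations with trivial canonical class}, Invent. Math. 213 (2018).
\bibitem{Mor} S.~Mori, \emph{Threefolds whose canonical bundles are not numerically effective}, Ann. of Math. 116 (1982).
\bibitem{Ou} W.~Ou, \emph{A characterization of uniruled compact K\"ahler manifolds}, arXiv:2501.18088.
\bibitem{Per} J.~V.~Pereira, \emph{Global stability for holomorphic foliations on Kaehler manifolds}, Qual. Theory Dyn. Syst. 2 (2001).
\bibitem{PT} J.~V.~Pereira, F.~Touzet, \emph{Foliations with vanishing Chern classes}, Bull. Braz. Math. Soc. 44 (2013).
\bibitem{Pol} A.~Polishchuk, \emph{Algebraic geometry of Poisson brackets}, J. Math. Sci. 84 (1997).
\bibitem{Som} A.~J.~Sommese, \emph{Holomorphic vector-fields on compact Kaehler manifolds}, Math. Ann. 210 (1974).
\bibitem{Tou} F.~Touzet, \emph{Feuilletages holomorphes de codimension un dont la classe canonique est triviale}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).
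\bibitem{UY} K.~Uhlenbeck, S.-T.~Yau, \emph{On the existence of Hermitian--Yang--Mills connections in stable vector bundles}, Comm. Pure Appl. Math. 39 (1986).
\bibitem{Wang} B.~Wang, \emph{Torsion points on the cohomology jump loci of compact K\"ahler manifolds}, Math. Res. Lett. 23 (2016).
\bibitem{Wei} A.~Weinstein, \emph{The local structure of Poisson manifolds}, J. Differential Geom. 18 (1983).
\end{thebibliography}
\end{document}
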